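\documentclass[12pt, letterpaper, leqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{remark}[equation]{Remark}
\newtheorem{exampleinner}[equation]{Example}
\newenvironment{example}{\begin{exampleinner}}{\hfill$\diamondsuit$\end{exampleinner}}

\newcommand{\LL}{\mathbb L}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\G}{\mathbb G}
\newcommand{\M}{\mathcal M}
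\newcommand{\Mhat}{\widehat{\mathcal M}}
\newcommand{\calO}{\mathcal O}
\newcommand{\calC}{\mathcal C}
\newcommand{\calL}{\mathcal L}
\newcommand{\calZ}{\mathcal Z}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}

\title{Motivic counting of curves on horospherical and spherical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the motivic Batyrev--Manin--Peyre principle for curves of any genus on smooth projective split horospherical varieties over any field. For rational curves, we also prove it for smooth projective equivariant compactifications of split reductive groups and, in characteristic $0$, for smooth projective split spherical varieties with connected generic Borel stabilizer. The limits are taken in the Grothendieck ring of varieties completed by dimension, and the error terms decay exponentially.
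\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The conjectures of Batyrev, Manin, and Peyre \cite{FMT89,BM90,Pey95} predict the number of rational points of bounded height on varieties which are close to being Fano. Much of the evidence comes from varieties with a large group action. The predictions are known for flag varieties \cite{FMT89}, toric varieties \cite{BT98}, toric bundles over flag varieties \cite{ST99}, and wonderful compactifications of adjoint groups \cite{STT07}. All of these varieties are spherical, and the first three kinds are horospherical.

Over the function field of a curve $C$, the rational points of a constant variety $X$ are the morphisms $C\to X$. The morphisms of a given degree form a variety, which has a class in the Grothendieck ring. Peyre asked whether this class, suitably normalized, converges to an Euler product as the degree grows. The expected answer is called the \textit{motivic Batyrev--Manin--Peyre principle}; see \cite{Bou09,Fai23} for its formulation.

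The best understood case is that of split toric varieties, which were treated by Bourqui \cite{Bou09}, Bilu, Das, and Howe \cite{BDH22}, Faisant \cite{Fai23,Fai25}, and Bilu and Faisant \cite{BF26}. The paper \cite{Fai23} also treats rational curves on twisted products with toric fibres. For flag varieties there are Kapranov's motivic Eisenstein series \cite{Kap00} and work of Chambert-Loir and Peyre reported in \cite{Pey04}. There are further results for compactifications of vector groups \cite{CLL16,Bil23,Fai21} and for hypersurfaces of low degree \cite{BB23,Bur26}.

Two notions of convergence appear in this literature. The original one uses the filtration of the Grothendieck ring by dimension. The other uses the weights of a cohomological realization, and it is the one used in \cite{Bil23,Fai21,BB23}. Convergence in dimension is the stronger statement: the error term must be a combination of varieties of small dimension, and cancellation in cohomology is not enough.

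In this paper, we prove convergence in dimension for two large classes of spherical varieties. Specifically, we do the following:
\begin{itemize}[leftmargin=2.5em]
\item We count the \textit{principal parts} of maps from a curve to a compactification of a solvable group; see Theorem \ref{thm:principal parts}.
\item We give an exact formula for the space of rational curves on such a compactification, and we apply it to spherical varieties; see Theorem \ref{thm:genus zero} and Corollary \ref{cor:spherical}.
\item We show that maps from $C$ to a flag variety are equidistributed over the Picard variety of $C$; see Theorem \ref{thm:flag}.
\item Finally, we prove the principle in every genus for horospherical varieties; see Theorem \ref{thm:horospherical}.
\end{itemize}

\subsection*{Summary of results}

Let $k$ be any field. Let $C$ be a smooth projective geometrically connected curve of genus $g$ over $k$ which has a $k$-point, and let $J$ be its Jacobian. We write $\LL=[\mathbb A^1]$, and we let $\Mhat_k$ denote the completion by dimension of the localized Grothendieck ring. In positive characteristic we make the usual modification that radicial surjections count as isomorphisms (see Section \ref{subsec:rings}).

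For a smooth projective variety $X$ of dimension $n$ and Picard rank $\rho$, the predicted limit is
\begin{equation}\label{eq:tau}
\tau(X,C):=\LL^{(1-g)n}\left(\frac{[J]\,\LL^{1-g}}{\LL-1}\right)^{\rho}\ \prod_{x\in C}\left((1-\LL^{-1})^{\rho}\,\frac{[X]}{\LL^n}\right),
\end{equation}
where the last factor is a motivic Euler product. For each of our varieties, the effective cone is generated by finitely many prime divisors $D_1,\ldots,D_m$ which are stable under a Borel subgroup. We record a curve class $d\in\Hom(\Pic X,\Z)$ by the numbers $d_i=D_i\cdot d$. Thus $d$ moves away from the boundary of the dual of the effective cone exactly when $\min d:=\min_i d_i$ tends to infinity.

Our first main result concerns horospherical varieties, i.e.\ equivariant compactifications of homogeneous torus bundles over flag varieties (see Definition \ref{def:horospherical}). We do not assume that $X$ is Fano, or that $X$ maps to the flag variety.

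\begin{theorem*}[Theorem \ref{thm:horospherical}]
Let $X$ be a smooth projective split horospherical variety over $k$, and let $\Hom^\circ_d(C,X)$ be the space of morphisms of class $d$ which meet the open orbit. There are constants $\varepsilon>0$ and $A$ such that, whenever $\min d\geq 0$,
\[
[\Hom_d^\circ(C,X)]\,\LL^{K_X\cdot d}=\tau(X,C)+O(\LL^{A-\varepsilon\min d})\qquad\text{in }\Mhat_k.
\]
\end{theorem*}

In particular, $\Hom^\circ_d(C,X)$ is geometrically irreducible of the expected dimension when $\min d$ is large, in every genus and every characteristic (see Corollary \ref{cor:irreducible}).

For rational curves we can go well beyond the horospherical case.

\begin{theorem*}[Corollary \ref{cor:spherical}]
Let $X$ be a smooth projective variety over $k$ of one of the following kinds:
\begin{enumerate}
\item a $G\times G$-equivariant compactification of a split reductive group $G$;
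\item a split spherical variety with connected generic Borel stabilizer, where $\operatorname{char}k=0$.
\end{enumerate}
Then the same formula holds for $C=\PP^1$ and the morphisms which meet the open Borel orbit.
\end{theorem*}

The proofs build on two older ideas. The first is to describe a map to a compactified solvable group by its poles and principal parts. This was used in topology by Gravesen \cite{Gra89} and by Boyer, Hurtubise, and Milgram \cite{BHM01}, and it underlies the Zastava spaces of \cite{BFGM02,SW22}. In genus $0$, all principal parts of the correct degree come from maps, and this gives the second theorem.

In positive genus there are obstructions, and we have to show that they are equidistributed. Here we follow the outline of Harder's computation of the residue of an Eisenstein series \cite{Har74}: reduce to rank one, show that the residue does not depend on the bundle, and evaluate it by averaging over unipotent bundles. In place of functional equations, we use dimension estimates and a descent to dominant degrees. This lets us prescribe the line bundles of a map, and not only their degrees. The passage from flag varieties to horospherical varieties needs this refinement.

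\subsection*{Comments on other spherical varieties}

We do not settle the principle for all spherical varieties. If the generic Borel stabilizer is disconnected, as it is for complete quadrics, then principal parts interact with finite covers of $C$ and our Euler product is not available. For spherical varieties which are not horospherical, our results are limited to genus $0$, because our equidistribution argument uses the projection of the open orbit to a flag variety.

\section{Notation for motivic classes}

Throughout this paper, $k$, $C$, $g$, and $J$ are as above, and we fix a point $c\in C(k)$. For $d\in\Z^m$ we write $|d|=\sum_i d_i$. For background on this section, see \cite{CNS18}.

\subsection{Grothendieck rings}\label{subsec:rings}

We work with constructible subsets of $k$-schemes of finite type. A map between such sets is a map on geometric points whose graph is constructible over $k$. Quotients by constructible equivalence relations exist in this category.

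In characteristic $0$, the Grothendieck ring of this category is $K_0(\mathrm{Var}_k)$. In general, it is the quotient of $K_0(\mathrm{Var}_k)$ which identifies the source and target of each radicial surjection \cite{NS11}. This ring does not change when we pass to the perfect closure, so we assume from now on that $k$ is perfect. The letter $F$ always denotes a perfect extension of $k$.

Let $\M_k$ be the localization of this ring at $\LL$. We write $a=O(\LL^\delta)$ if $a$ is a $\Z$-linear combination of classes $[Y]\LL^{-i}$ with $\dim Y-i\leq\delta$. The ring $\Mhat_k$ is the completion for this filtration, and we use the same notation there. Note that a sum of any number of terms which are $O(\LL^\delta)$ is again $O(\LL^\delta)$.

A \emph{constructible function} on a constructible set $S$ is an element $a$ of the analogous ring of sets over $S$. It has a value $a(s)\in\M_F$ at each $s\in S(F)$, and an integral $\int_S a\in\M_k$. We use the following standard facts.
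\begin{enumerate}[leftmargin=1.5cm,label=(K\arabic*)]
\item\label{K1} A constructible function is determined by its values. If all its values are $O(\LL^\delta)$, then $\int_S a=O(\LL^{\delta+\dim S})$. Both statements follow by spreading out and noetherian induction.
\item\label{K2} The Poincar\'e polynomial extends continuously to $\Mhat_k$. For a nonempty constructible set $Y$ it has degree $2\dim Y$, and its leading coefficient is the number of geometric components of that dimension \cite{NS11}. In particular, $[Y]=O(\LL^\delta)$ if and only if $\dim Y\leq\delta$.
\item\label{K3} If $Y$ is a $k$-rational variety, then $[Y]=\LL^{\dim Y}(1+O(\LL^{-1}))$, which is a unit in $\Mhat_k$.
\item\label{K4} A homogeneous space under a split solvable group is isomorphic to some $\G_m^a\times\mathbb A^b$ \cite{Ros63}. In particular, it has a rational point, and torsors under such a group are trivial.
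\end{enumerate}

\subsection{Divisors and Euler products}

For $d\in\N^m$, set $\Sym^d:=\prod_i\Sym^{d_i}C$ and $\Pic^d:=\prod_i\Pic^{d_i}C$. A geometric point of $\Sym^d$ is a finite sum $\sum_x e_x x$ with $e_x\in\N^m$. Since $C(k)\neq\varnothing$, a point of $\Pic^d(F)$ is a tuple $L=(L_i)$ of line bundles on $C_F$. Set
\[
\beta:=\frac{\LL^{1-g}}{\LL-1}.
\]
By Riemann--Roch, the linear system of a line bundle $M$ of degree $q\geq0$ satisfies
\begin{equation}\label{eq:linear system}
[\PP H^0(M)]\,\LL^{-q}=\beta+O(\LL^{2g-q}),
\end{equation}
and both $\beta$ and the left side are $O(\LL^0)$.

Given constructible sets $\Lambda_e$ for $e\in\N^m\setminus\{0\}$, let $\Conf_d(\Lambda)$ be the set of finite subsets of $C$ in which each point $x$ carries a label in some $\Lambda_{e_x}$, with $\sum_x e_x=d$. It maps to $\Sym^d$.

The \emph{motivic Euler product} extends this construction to virtual labels; see \cite{GLM04}, \cite[Chapter 3]{Bil23}, and \cite{BH21}. We keep track of the underlying divisor. Thus a series $\Phi=1+\sum_{e\neq0}a_et^e$ with $a_e\in\M_k$ determines constructible functions $\Phi_d$ on $\Sym^d$, which have the following properties.
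\begin{enumerate}[leftmargin=1.5cm,label=(E\arabic*)]
\item\label{E1} If $a_e=[\Lambda_e]$ for all $e$, then $\Phi_d$ is the class of $\Conf_d(\Lambda)\to\Sym^d$.
\item\label{E2} Products of series correspond to convolution with respect to addition of divisors.
\item\label{E3} For $w\in\Z^m$, replacing each $a_e$ by $\LL^{w\cdot e}a_e$ multiplies $\Phi_d$ by $\LL^{w\cdot d}$. If $a_e=O(\LL^{\delta_e})$ for all $e$, then $\Phi_d(\sum e_xx)=O(\LL^{\sum\delta_{e_x}})$, where the sum is over the geometric support.
\item\label{E4} Suppose that $a_e=O(\LL^{-1-\varepsilon|e|})$ for some $\varepsilon>0$. Then $\sum_d\int\Phi_d$ converges and depends only on $a=1+\sum_e a_e\in\Mhat_k$. We denote it by $\prod_{x\in C}a$. It is a unit, and it is multiplicative in $a$.
\end{enumerate}
For example, $\prod_{x\in C}(1-\LL^{-s})=Z_C(\LL^{-s})^{-1}$ for $s\geq2$, where $Z_C(t)=\sum_q[\Sym^qC]t^q$.

\begin{notation}[Approximation]
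Suppose that $a\in\Mhat_F$ depends on a degree $d$, and possibly on a field $F$ and further data such as $L\in\Pic^d(F)$. We write $a\approx\tau$ if there are constants $\varepsilon>0$ and $A$, independent of all these data, such that $a=\tau+O(\LL^{A-\varepsilon\min d})$.
\end{notation}

\subsection{Arcs}

Set $R:=F[[t]]$ and $K:=F((t))$. For a smooth variety $Y$ of dimension $n$, let $J_lY$ be the variety of arcs modulo $t^{l+1}$. A \emph{cylinder} $W\subseteq Y(R)$ is the preimage of a constructible set $W_l\subseteq J_lY$, and its volume is $\vol(W):=[W_l]\LL^{-n(l+1)}$. As with constructible sets, statements about sets of arcs refer to all algebraically closed extensions of $F$.

We use the change of variables formula in the following form; see \cite{Seb04,LS03,CNS18}.

\begin{lemma}[Change of variables]\label{lem:change}
Let $Y$ and $Y'$ be smooth $F$-varieties, and let $\eta:Y_K\to Y'_K$ be an open immersion. Let $W\subseteq Y(R)$ be a cylinder such that $\eta(W)\subseteq Y'(R)$, and suppose that the Jacobian of $\eta$ has constant order $j\in\Z$ on $W$. Then $\eta(W)$ is a cylinder and $\vol(\eta(W))=\LL^{-j}\vol(W)$.
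\end{lemma}

\subsection{Flag varieties}\label{subsec:flags}

When discussing flag varieties, we let $G$ be a split simply connected semisimple group, $B$ a Borel subgroup, and $\Delta$ the set of simple roots. For $I\subseteq\Delta$, let $P=P_I\supseteq B$ be the parabolic subgroup whose Levi subgroup has simple roots $I$. We call $\calC:=\Delta\setminus I$ the set of \emph{colours}.

The unipotent radical $U_P$ of the opposite parabolic embeds in $G/P$ as the big cell. The complement is the union of the Schubert divisors $D_\alpha$ for $\alpha\in\calC$, and these are rational varieties. The line bundles $\calL_\alpha:=\calO(D_\alpha)$ are globally generated and form a basis of $\Pic(G/P)$. In this basis, all coefficients of $-K_{G/P}$ are at least $2$, and they are equal to $2$ when $P=B$.

\section{Principal parts}

In this section, we define the principal parts of a map from $C$ to a compactification of a solvable group, and we count all possible collections of principal parts.

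\subsection{Solvable compactifications}

\begin{definition}[Solvable compactification]\label{def:solvable}
Let $N=U\rtimes T$, where $U$ is split unipotent and $T$ is a split torus. A \emph{solvable compactification} is a smooth projective $N$-variety $X$ with a point $x_0\in X(k)$ which satisfies the following:
\begin{enumerate}[leftmargin=1.7cm,label=(SC\arabic*)]
\item\label{SC1} The orbit map $N\to X$ of $x_0$ is an open immersion.
\item\label{SC2} The components $D_1,\ldots,D_m$ of $D:=X\setminus N$ are $k$-rational.
\end{enumerate}
\end{definition}

The $D_i$ are divisors because $N$ is affine. Set $n:=\dim X$ and $r:=\dim T$. A character $\chi$ of $T$ is a rational function on $X$, and we define cocharacters $v_i$ of $T$ by $\operatorname{div}\chi=\sum_i\langle\chi,v_i\rangle D_i$. Then $\Pic X$ is the quotient of $\Z^m$ by these divisors, so $\rho=m-r$. Hence a curve class is a tuple $d\in\Z^m$ with $\sum_i d_iv_i=0$.

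A basis of $\operatorname{Lie}N$ gives $n$ vector fields on $X$. They are independent on $N$ and tangent to $D$. Their wedge product therefore has divisor
\[
-K_X=\sum_i\kappa_iD_i\qquad\text{with }\kappa_i\geq1.
\]
We write $\omega(X):=\prod_{x\in C}\big((1-\LL^{-1})^\rho[X]\LL^{-n}\big)$ for the Euler product in \eqref{eq:tau}. The proof of Theorem \ref{thm:principal parts} shows that it converges.

\subsection{Local principal parts}

Since $X$ is proper, an element $\gamma\in N(K)$ is an arc of $X$. Let $e(\gamma):=(\ord_\gamma D_i)_i\in\N^m$, and let $X(R)_e$ be the cylinder of arcs with $e(\gamma)=e$. Note that $X(R)_0=N(R)$. A \emph{principal part} of order $e$ is an element of
\[
\Lambda_e:=N(R)\backslash X(R)_e.
\]

\begin{lemma}[Classes of principal parts]\label{lem:local}
The set $\Lambda_e$ is constructible. The classes $\varphi_e:=[\Lambda_e]\LL^{-\kappa\cdot e}$ satisfy the following, for some integer $\mu\geq1$:
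\begin{enumerate}
\item $\varphi_e=\LL^{-1}+O(\LL^{-2})$ if $|e|=1$.
\item $\varphi_e=O(\LL^{-\max(2,|e|/\mu)})$ if $|e|\geq2$.
\item $\sum_e\varphi_e=(1-\LL^{-1})^{-r}[X]\LL^{-n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $j:=\kappa\cdot e$ and fix $l\geq 2j$. For $\gamma\in X(R)_e$, the orbit map $N_R\to X_R$ of $\gamma$ is an open immersion on generic fibres. By the definition of $\kappa$, its Jacobian has order $j$ at every point of $N(R)$. By Newton's lemma, any arc which agrees with $\gamma$ modulo $t^{l+1}$ equals $\nu\gamma$ for some $\nu\in N(R)$ with $\nu\equiv1\bmod t$. Therefore $\Lambda_e$ is the quotient of a constructible subset of $J_lX$ by the split solvable group $J_lN$.

The orbit above an $F$-point of $\Lambda_e$ has an $F$-point by \ref{K4}, which lifts to an arc $\gamma$ over $F$. Lemma \ref{lem:change} gives $\vol(N(R)\gamma)=\LL^{-j}\vol(N(R))=\LL^{-j}(1-\LL^{-1})^r$. By \ref{K1}, we get
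\[
\vol(X(R)_e)=(1-\LL^{-1})^r\varphi_e.
\]

If $e$ is the $i$-th basis vector, then $X(R)_e$ consists of the arcs which meet $D$ transversally at a point of the open set $D_i^\circ\subseteq D_i$ where $D$ is smooth. Its volume is $[D_i^\circ]\LL^{-n}(1-\LL^{-1})$, so (1) follows from \ref{SC2} and \ref{K3}. Part (2) follows from Proposition \ref{prop:contact}. That proposition also shows that the volume of the arcs with $\ord D\geq q$ tends to $0$ as $q\to\infty$. Hence $\sum_e\vol(X(R)_e)=[X]\LL^{-n}$, which gives (3).
\end{proof}

\subsection{Global principal parts}

Using finitely many \'etale coordinates on $C$, we choose a local parameter at each point $x$, constructibly in $x$. This identifies the completed local ring $R_x$ and its fraction field $K_x$ with $R$ and $K$.

\begin{notation}[Collections of principal parts]
Set $\calZ_d=\calZ_d^X:=\Conf_d(\Lambda)$. For $L\in\Pic^d(F)$, let $\calZ(L)$ be the fibre of $\calZ_d\to\Sym^d\to\Pic^d$ over $L$. Let $\Hom^N_d(C,X)$ be the space of morphisms of class $d$ which meet $N$.
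\end{notation}

A morphism which meets $N$ is the same as an element $f\in N(F(C))$. Taking the coset of $f$ at every point gives a map
\begin{equation}\label{eq:pp}
\Hom^N_d(C,X)\longrightarrow\calZ_d.
\end{equation}
If $f$ and $f'$ have the same image, then $f'f^{-1}$ is a morphism $C\to N$, so it is constant. Thus every nonempty fibre is an $N$-torsor.

\begin{remark}[Dimension bound]\label{rmk:dimension}
Lemma \ref{lem:local} gives $\dim\Lambda_e\leq\kappa\cdot e-1$ for $e\neq0$. Hence $\dim\calZ_d\leq\kappa\cdot d$, and $\dim\Hom_d^N(C,X)\leq\kappa\cdot d+n$. A flag variety $G/P$ is a solvable compactification of $U_P$, and it is covered by finitely many translates of the big cell. So in this case the same bound holds for the space $\Hom_d(C,G/P)$ of all morphisms of class $d$.
\end{remark}

\begin{theorem}[Counting principal parts]\label{thm:principal parts}
Let $X$ be a solvable compactification. For $d\in\N^m$ and $L\in\Pic^d(F)$, we have
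\[
[\calZ(L)]\,\LL^{-\kappa\cdot d}\approx\beta^m\,\omega(X).
\]
\end{theorem}

\begin{proof}
Set $\Phi:=\sum_e\varphi_et^e$, and write
\[
\Psi:=\Phi\cdot\prod_i(1-\LL^{-1}t_i)=1+\sum_{e\neq0}\psi_et^e.
\]
Parts (1) and (2) of Lemma \ref{lem:local} give $\psi_e=O(\LL^{-\max(2,|e|/\mu)})$ for all $e\neq0$. Hence $\psi_e=O(\LL^{-1-\varepsilon|e|})$ with $\varepsilon=1/(2\mu)$. By part (3) and \ref{E4}, we have $\sum_b\int\Psi_b=\omega(X)$.

The series $\prod_i(1-\LL^{-1}t_i)^{-1}$ corresponds to the constant functions $\LL^{-|d|}$ on $\Sym^d$. Therefore \ref{E1}--\ref{E3} give
\[
[\calZ(L)]\,\LL^{-\kappa\cdot d}=\sum_{b\leq d}\ \int_{E\in\Sym^b}\Psi_b(E)\prod_i\frac{[\PP H^0(L_i(-E_i))]}{\LL^{d_i-b_i}}.
\]
By \eqref{eq:linear system}, the product over $i$ is $\beta^m+O(\LL^{2g-\min(d-b)})$. The divisors $E$ whose support has $q$ points form a set of dimension at most $q$, and on this set $\Psi_b(E)=O(\LL^{-q-\varepsilon|b|})$. So the term indexed by $b$ is
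\[
\beta^m\int\Psi_b+O(\LL^{2g-\varepsilon|b|-\min(d-b)}),
\]
and $\varepsilon|b|+\min(d-b)\geq\varepsilon\min d$. If $b\not\leq d$, then $|b|>\min d$, so $\int\Psi_b=O(\LL^{-\varepsilon\min d})$. The result follows.
\end{proof}

We finish this section with a criterion for realizing unipotent principal parts.

\begin{lemma}[Mittag-Leffler]\label{lem:ML}
Suppose that $F$ is algebraically closed, and let $C'\subseteq C_F$ be a nonempty open subset with $H^1(C',\calO)=0$. Given cosets in $U(R_x)\backslash U(K_x)$ for $x\in C'$, almost all trivial, there is an element of $U(F(C))$ which lies in all of them.
\end{lemma}

\begin{proof}
We use induction on $\dim U$. Choose a split normal subgroup $U'$ with $U/U'\cong\G_a$. Since $H^1(C',\calO)=0$, a rational function realizes the images of the cosets in $R_x\backslash K_x$. Lift it to $u\in U(F(C))$. After multiplying on the right by $u^{-1}$, each coset has a representative in $U'(K_x)$, and almost all are still trivial. Now apply the induction hypothesis to $U'$.
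\end{proof}

\section{Rational curves on spherical varieties}

In this section we take $C=\PP^1$. We show that principal parts give a complete description of rational curves, and then we apply this to spherical varieties.

\subsection{The exact formula}

\begin{theorem}[Rational curves]\label{thm:genus zero}
Let $X$ be a solvable compactification, and let $d\in\N^m$ be a curve class. Then $[\Hom^N_d(\PP^1,X)]=[N][\calZ_d]$, and
\[
[\Hom_d^N(\PP^1,X)]\,\LL^{K_X\cdot d}\approx\tau(X,\PP^1).
\]
\end{theorem}

\begin{proof}
We first show that \eqref{eq:pp} is surjective. Take a geometric point of $\calZ_d$, with principal parts $N(R_x)\gamma_x$ of orders $e_x$. The image of $\gamma_x$ in $T(K_x)$ has valuation $\sum_i(e_x)_iv_i$. These valuations add up to $\sum_id_iv_i=0$, so they are the valuations of some $s\in T(F(\PP^1))$. Then each coset $N(R_x)\gamma_xs^{-1}$ has a representative in $U(K_x)$. By Lemma \ref{lem:ML}, some $u\in U(F(\PP^1))$ lies in all these cosets, and $us$ has the required principal parts.

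Thus all fibres of \eqref{eq:pp} are $N$-torsors, and the first claim follows from \ref{K1} and \ref{K4}. In genus $0$, the variety $\Pic^d$ is a point and $[N]=\LL^n\beta^{-r}$. So Theorem \ref{thm:principal parts} gives the limit $\LL^n\beta^{m-r}\omega(X)=\tau(X,\PP^1)$.
\end{proof}

\subsection{Spherical varieties}

In this subsection, $G$ denotes any split connected reductive group, with a Borel subgroup $B$ and a split maximal torus $T_G\subseteq B$. We call a spherical $G$-variety \emph{split} if its $B$-stable prime divisors are geometrically irreducible.

\begin{corollary}[Rational curves on spherical varieties]\label{cor:spherical}
Let $X$ be a smooth projective variety of one of the following kinds:
\begin{enumerate}
\item a $G\times G$-equivariant compactification of $G$;
\item a split spherical $G$-variety such that the points of the open $B$-orbit have connected stabilizers in $B$, where $\operatorname{char}k=0$.
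\end{enumerate}
Then $X$ is a solvable compactification in which $N$ is the open Borel orbit. In particular, Theorem \ref{thm:genus zero} applies to $X$.
\end{corollary}

\begin{proof}
In case (1), the group $N=B^-\times R_u(B)$ acts simply transitively on the big cell of $G$, where $B^-$ is the opposite Borel subgroup. The boundary components are geometrically irreducible. This is clear for the closures of the Bruhat cells. A $G\times G$-stable divisor is determined by the values of its valuation on Borel eigenfunctions \cite{Kno91}, and these eigenfunctions are defined over $k$ up to scalars, so the divisor is Galois invariant.

In case (2), let $X^\circ$ be the open $B$-orbit, which has a $k$-point by \ref{K4}. Let $Q\supseteq B$ be its stabilizer. By the local structure theorem \cite{BLV86}, the group $R_u(Q)$ acts freely on $X^\circ$, and the quotient is $T_G/T_0$, where $T_0$ is the image in $T_G$ of a stabilizer in $B$. By assumption $T_0$ is a subtorus, so it has a complement $T$. Then $N=R_u(Q)\rtimes T$ acts simply transitively on $X^\circ$.

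This proves \ref{SC1}. In both cases the Borel subgroup has finitely many orbits on $X$ \cite{Kno95}, so each boundary component contains a dense orbit. Thus \ref{SC2} follows from \ref{K4}.
\end{proof}

\subsection{Examples}

\begin{example}
Consider $X=\PP^1$ and $N=\G_a$. Then $m=1$ and $\kappa=2$, and $\Lambda_e\cong\G_m\times\mathbb A^{e-1}$ is the set of polar parts of order exactly $e$. The constant is
\[
\tau(\PP^1,\PP^1)=\LL\cdot\frac{\LL}{\LL-1}\cdot Z_{\PP^1}(\LL^{-2})^{-1}=\LL-\LL^{-1}.
\]
This agrees with the classical formula $[\Hom_d(\PP^1,\PP^1)]=\LL^{2d+1}-\LL^{2d-1}$ for $d\geq1$.
\end{example}

\begin{example}
Let $X$ be the wonderful compactification of a split adjoint group of rank $r$. The boundary consists of $r$ colours and $r$ invariant divisors, so $m=2r$ and $\rho=r$. Corollary \ref{cor:spherical} applies in every Dynkin type and every characteristic. For $r\geq 1$ these varieties are not horospherical under $G\times G$.
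\end{example}

\section{Curves on horospherical varieties}

We now return to a curve $C$ of any genus, and to the notation of Section \ref{subsec:flags}.

\subsection{Flag varieties}

For $e\in\N^{\calC}$ and $L\in\Pic^e(F)$, let $\Hom(C,G/P;L)$ be the space of morphisms $\phi$ with $\phi^*\calL_\alpha\cong L_\alpha$ for all $\alpha\in\calC$. The proof of the following theorem is in Section \ref{sec:proof}.

\begin{theorem}[Maps with prescribed line bundles]\label{thm:flag}
For $P\neq G$, we have
\[
[\Hom(C,G/P;L)]\,\LL^{-\kappa\cdot e}\approx\LL^{(1-g)\dim G/P}\,\beta^{\#\calC}\,\omega(G/P).
\]
\end{theorem}

Together with Theorem \ref{thm:principal parts}, this gives
\begin{equation}\label{eq:comparison}
\Big([\Hom(C,G/P;L)]-\LL^{(1-g)\dim G/P}\,[\calZ^{G/P}(L)]\Big)\LL^{-\kappa\cdot e}\approx0.
\end{equation}
When $P=G$, the left side is $0$.

\subsection{Horospherical varieties}

\begin{definition}[Split horospherical variety]\label{def:horospherical}
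Let $T$ be a split torus with a homomorphism $P\to T$, and let $\pi:X_0:=G\times^PT\to G/P$ be the associated $T$-torsor. A \emph{split horospherical variety} is a normal $G\times T$-variety which contains $X_0$ as a dense open orbit.
\end{definition}

\begin{remark}[Comparison with the usual definition]
One usually starts with a normal embedding of $G'/H$, where $G'$ is reductive and $H$ is the kernel of a surjection from a parabolic subgroup onto a torus $T$. The action of $T$ extends to every such embedding, by the Luna--Vust theory \cite{Kno91}. Taking $G$ to be the simply connected cover of the derived group of $G'$ gives Definition \ref{def:horospherical}.
\end{remark}

Let $X$ be a smooth projective split horospherical variety. The group $N:=U_P\times T$ satisfies \ref{SC1} at the base point $x_0\in X_0$. The boundary components are of two kinds. For $\alpha\in\calC$, we have the closure of $\pi^{-1}(D_\alpha)$, which we also denote by $D_\alpha$. The remaining $D_i$ lie outside $X_0$ and are $G\times T$-stable; for these we set $\calL_i:=\calO_{G/P}$. We regard $\N^\calC$ as a subset of $\N^m$. Since $\pi$ is a $T$-torsor, the numbers $\kappa_\alpha$ are the same for $X$ and for $G/P$. In particular, $\kappa_\alpha\geq2$.

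For $\gamma\in X_0(K)$, the point $\bar\gamma:=\pi(\gamma)$ is an arc of $G/P$. There is a unique cocharacter $v=v(\gamma)$ of $T$ such that $\gamma\in t^vX_0(R)$. Set $a(v):=e(t^vx_0)\in\N^m$. Evaluating characters on $t^vx_0$ shows that
\begin{equation}\label{eq:av}
v=\sum_ia_i(v)\,v_i.
\end{equation}
In particular, $a$ is injective, and the $v_i$ generate the cocharacter lattice. The following lemma is close to the description of arcs by Batyrev and Moreau \cite{BM13}.

\begin{lemma}[Arcs on a horospherical variety]\label{lem:horo arcs}
We have the following:
\begin{enumerate}
\item For $\gamma\in X_0(K)$, the isomorphism $\calO(D_i)|_{X_0}\cong\pi^*\calL_i$ identifies the lattice $\gamma^*\calO(D_i)$ with $t^{-a_i(v(\gamma))}\,\bar\gamma^*\calL_i$.
\item The map $\gamma\mapsto(\bar\gamma,v(\gamma))$ identifies principal parts for $X$ with pairs consisting of a principal part for $G/P$ and a cocharacter of $T$. Moreover, $e(\gamma)=e(\bar\gamma)+a(v(\gamma))$.
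\item $X$ is a solvable compactification.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $G$ is simply connected and semisimple, line bundles on $X$ and on $X_0$ have unique $G$-linearizations. Also, $T$ preserves $D_i$. Hence the isomorphism in (1) is $G\times T$-equivariant, and the relative position of the two lattices is constant on $(G\times T)(R)$-orbits. The orbit of $\gamma$ contains $t^{v(\gamma)}x_0$. For this arc, (1) is the definition of $a_i$, because its projection is a constant arc in the big cell.

The formula in (2) follows by applying (1) to the canonical section of $\calO(D_i)$. We have $N(K)=U_P(K)\times T(K)$, and multiplying $\gamma$ by $t^w$ adds $w$ to $v(\gamma)$. This gives the bijection.

For (3), each $D_\alpha$ is birational to the product of $T$ and a Schubert divisor, so it is rational. Suppose that $D_i$ is $G\times T$-stable and that $e(\gamma)$ is the $i$-th basis vector. Then (2) and \eqref{eq:av} force $e(\bar\gamma)=0$ and $v(\gamma)=v_i$. So these arcs form a single $N(R)$-orbit, and their centres form a dense $N$-orbit in $D_i$. Thus $D_i$ is rational by \ref{K4}.
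\end{proof}

\subsection{The count}

Let $\Hom_d^\circ(C,X)$ be the space of morphisms of class $d$ which meet $X_0$.

\begin{theorem}[Curves on horospherical varieties]\label{thm:horospherical}
Let $X$ be a smooth projective split horospherical variety. For curve classes $d\in\N^m$, we have
\[
[\Hom_d^\circ(C,X)]\,\LL^{K_X\cdot d}\approx\tau(X,C).
\]
\end{theorem}

\begin{proof}
For $b\in\N^m$, let $\mathcal V_b$ be the set of divisors $z=\sum_xw_xx$ on $C$ whose coefficients $w_x$ are cocharacters of $T$ with $\sum_xa(w_x)=b$. Write $z_i:=\sum_xa_i(w_x)x$. By \eqref{eq:av}, the map $z\mapsto(z_i)$ embeds $\mathcal V_b$ in $\Sym^b$, so $\dim\mathcal V_b\leq|b|$. Lemma \ref{lem:horo arcs}(2) gives
\[
\calZ^X_d=\bigsqcup_{e+b=d}\calZ_e^{G/P}\times\mathcal V_b.
\]
We compare this with
\[
\mathcal Y_d:=\bigsqcup_{e+b=d}\Hom_e(C,G/P)\times\mathcal V_b,
\]
which we map to $\Pic^d$ by $(\phi,z)\mapsto(\phi^*\calL_i\otimes\calO(z_i))_i$. Let $\mathcal Y(L)$ denote the fibre over $L$.

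We first relate $\mathcal Y_d$ to morphisms. A morphism $f$ which meets $X_0$ is the same as a morphism $\phi:C\to G/P$ together with a rational section of the $T$-torsor $\phi^*X_0$. Let $z$ be the divisor of this section. Lemma \ref{lem:horo arcs}(1) gives $f^*\calO(D_i)\cong\phi^*\calL_i\otimes\calO(z_i)$. So we get a map $\Hom_d^\circ(C,X)\to\mathcal Y_d$, and its nonempty fibres are $T$-torsors.

We claim that its image is the preimage of
\[
\Pi_d:=\Big\{L\in\Pic^d\ :\ \textstyle\bigotimes_iL_i^{\langle\chi,v_i\rangle}\cong\calO\text{ for all characters }\chi\text{ of }T\Big\}.
\]
To check this for a pair $(\phi,z)$, we may translate by $G$ and assume that $\phi$ meets the big cell. Then a rational section is an element $s\in T(F(C))$. By Lemma \ref{lem:horo arcs}(2) and \eqref{eq:av}, it has divisor $z$ exactly when
\[
\operatorname{div}\chi(s)=\sum_{\alpha\in\calC}\langle\chi,v_\alpha\rangle\,\phi^*D_\alpha+\sum_i\langle\chi,v_i\rangle\,z_i\qquad\text{for all }\chi.
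\]
Such an $s$ exists if and only if all these divisors are principal, which proves the claim.

Since the $v_i$ generate the cocharacter lattice, $\Pi_d$ is a translate of $J^\rho$ by the $k$-point $(\calO(d_ic))_i$. Thus
\begin{equation}\label{eq:hom integral}
[\Hom_d^\circ(C,X)]=(\LL-1)^r\int_{L\in\Pi_d}[\mathcal Y(L)],\qquad[\Pi_d]=[J]^\rho.
\end{equation}

Now fix $L$ and compare $[\mathcal Y(L)]$ with $\LL^{(1-g)(n-r)}[\calZ^X(L)]$, one $z\in\mathcal V_b$ at a time. Both fibres are empty unless $\calO(z_i)\cong L_i$ for all $i\notin\calC$. In that case, they are the two sets in \eqref{eq:comparison} for the line bundles $L_\alpha(-z_\alpha)$. We may assume that $\varepsilon\leq1$ in \eqref{eq:comparison}. After multiplying by $\LL^{-\kappa\cdot d}$, the contribution of $b$ to the difference is $O(\LL^\delta)$, where
\[
\delta=|b|-\kappa\cdot b+A-\varepsilon\min_{\alpha\in\calC}(d_\alpha-b_\alpha)
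\leq A-\sum_{\alpha\in\calC}b_\alpha-\varepsilon\min_{\alpha\in\calC}(d_\alpha-b_\alpha)
\leq A-\varepsilon\min d.
\]
Here we used that $\kappa_i\geq1$ for all $i$ and $\kappa_\alpha\geq2$ for $\alpha\in\calC$. If $\calC=\varnothing$, then the difference is $0$. In either case, Theorem \ref{thm:principal parts} for $X$ gives
\[
[\mathcal Y(L)]\,\LL^{-\kappa\cdot d}\approx\LL^{(1-g)(n-r)}\beta^m\omega(X).
\]
We substitute this in \eqref{eq:hom integral}. Since $m=\rho+r$ and $(\LL-1)\beta=\LL^{1-g}$, the limit is $\tau(X,C)$.
\end{proof}

\begin{corollary}[Irreducibility]\label{cor:irreducible}
If $\min d$ is large enough, then $\Hom_d^\circ(C,X)$ is geometrically irreducible of dimension $-K_X\cdot d+(1-g)n$.
\end{corollary}

\begin{proof}
The Poincar\'e series of $\tau(X,C)$ has degree $2(1-g)n$ and leading coefficient $1$. By \ref{K2}, the space has the stated dimension and exactly one geometric component of that dimension. By deformation theory, no component has smaller dimension.
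\end{proof}

\subsection{Examples}

\begin{example}
Consider $X=G/B$, and let $m_1,\ldots,m_\rho$ be the degrees of the Weyl group. Then $(1-\LL^{-1})^\rho[X]\LL^{-n}=\prod_i(1-\LL^{-m_i})$, so
\[
\tau(G/B,C)=\LL^{(1-g)n}\,([J]\beta)^\rho\prod_iZ_C(\LL^{-m_i})^{-1}.
\]
This has the same shape as the residue of the Eisenstein series in \cite{Har74}.
\end{example}

\begin{example}
Let $X$ be the variety of planes in $k^5$ which are isotropic for an alternating form of rank $4$. It is horospherical under $Sp_4$ \cite{Pas09}, and it has dimension $5$, Picard rank $1$, and index $4$. It is neither homogeneous nor a toric bundle over a flag variety. We have $[X]=(1+\LL+\LL^2+\LL^3)(1+\LL^2)$, so
\[
\lim_{d\to\infty}[\Hom_d^\circ(C,X)]\,\LL^{-4d}=\LL^{5(1-g)}\,[J]\,\beta\,\frac{Z_C(\LL^{-2})}{Z_C(\LL^{-4})^2},
\]
where $d$ denotes the Pl\"ucker degree.
\end{example}

\section{Proof of Theorem \ref{thm:flag}}\label{sec:proof}

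We begin with $Y:=G/B$. We first show that a limit exists, even when the map is prescribed on a finite subscheme of $C$. We then show that twisting does not change the limit. This allows us both to compute the limit and to pass to $G/P$.

Throughout this section, $n=\dim Y$. We identify a degree $d\in\Z^\Delta$ with $\sum_\alpha d_\alpha\alpha^\vee$. On a map of degree $d$, the relative tangent bundle of $Y\to G/P_{\{\alpha\}}$ has degree $\langle\alpha,d\rangle$. By Remark \ref{rmk:dimension}, we have
\begin{equation}\label{eq:apriori}
\dim\Hom_d(C,Y)\leq2|d|+n.
\end{equation}

\subsection{Changing one line bundle}

Fix a nonempty finite subscheme $\Sigma\subseteq C_F$ of length $\ell$. Let $Y_\Sigma$ be the variety of morphisms $\Sigma\to Y$. It contains an affine space as a dense open subset, so its class is a unit. For $L\in\Pic^d$ and $y\in Y_\Sigma$, both defined over some perfect extension of $F$, set
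\[
h(L,y):=[\{f\in\Hom(C,Y;L)\ :\ f|_\Sigma=y\}]\,\LL^{-2|d|}.
\]
In this subsection and the next, $A$ denotes a constant which depends only on $g$, $G$, and $\ell$. Its value may change from line to line.

\begin{lemma}\label{lem:rank one}
Let $\alpha\in\Delta$, and let $\lambda\geq1$ be an integer. Suppose that $L\in\Pic^d$ and $L'\in\Pic^{d'}$ differ only in the component $\alpha$, and that $y$ and $y'$ have the same image $\bar y:\Sigma\to G/P_{\{\alpha\}}$. If $\langle\alpha,d\rangle\geq5\lambda$ and $\langle\alpha,d'\rangle\geq5\lambda$, then
\[
h(L,y)=h(L',y')+O(\LL^{A-\lambda}).
\]
\end{lemma}

\begin{proof}
Write $Y\to G/P_{\{\alpha\}}$ as the bundle of lines in a rank $2$ vector bundle, with tautological line bundle $\calL_\alpha^{-1}$. Let $S$ be the set of morphisms $\phi:C\to G/P_{\{\alpha\}}$ such that $\phi|_\Sigma=\bar y$ and $\phi^*\calL_{\alpha'}\cong L_{\alpha'}$ for all $\alpha'\neq\alpha$. For $\phi\in S$, let $V$ be the pullback of the rank $2$ bundle. The lifts of $\phi$ with line bundle $L_\alpha$ are the nowhere vanishing sections of $V\otimes L_\alpha$, up to scalars. Set
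\[
i:=\langle\alpha,d\rangle=\deg(V\otimes L_\alpha),\qquad w:=2|d|-i.
\]
Note that $S$ and $w$ are the same for $(L,y)$ and $(L',y')$.

We first discard the very unstable bundles. Let $j(\phi)$ be the maximum of $2\deg M-\deg V$ over the geometric line subbundles $M\subseteq V$. Riemann--Roch gives $j(\phi)\geq-2g$. A subbundle which attains the maximum $j$ is a lift of $\phi$ whose degree $d''$ satisfies $\langle\alpha,d''\rangle=-j$, so $2|d''|=w-j$. By \eqref{eq:apriori}, the set $S_j\subseteq S$ where $j(\phi)=j$ satisfies
\begin{equation}\label{eq:unstable}
\dim S_j\leq w-j+n.
\end{equation}
In particular, $\dim S\leq w+A$. If $V\otimes L_\alpha$ has a nowhere vanishing section, then it is an extension of a line bundle of degree $i\geq0$ by $\calO$, so $h^0(V\otimes L_\alpha)\leq i+2$. Therefore the sets $S_j$ with $j>\lambda$ contribute $O(\LL^{A-\lambda})$ to $h(L,y)$.

Now fix $\phi$ with $j(\phi)\leq\lambda$. For a line bundle $M$, let $Q(M)$ be the set of sections of $V\otimes M$ whose restriction to $\Sigma$ generates the line $y\otimes M|_\Sigma$. Let $Q^*(M)\subseteq Q(M)$ consist of the nowhere vanishing sections. Set $q:=\deg(V\otimes M)$. The bound on $j(\phi)$ shows that $H^0(V\otimes M)=0$ if $q<-\lambda$. By Serre duality, it also shows that $H^1(V\otimes M)=0$ if $q>\lambda+4g-4$. Hence we have the following:
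\begin{enumerate}[label=(\alph*)]
\item If $q>\lambda+4g-4+2\ell$, then restriction to $\Sigma$ is surjective on sections. So $[Q(M)]=u\,\LL^{q-2\ell+2-2g}$, where $u$ is the class of the unit group of $\calO(\Sigma)$.
\item Otherwise, $\dim Q(M)\leq\lambda+A$. To see this, twist $M$ by a multiple of $c$ until $H^1$ vanishes. Moreover, $Q(M)$ is empty if $q<-\lambda$.
\end{enumerate}

A section in $Q(M)$ is nonzero, and its divisor of zeros $E$ avoids $\Sigma$. So $Q(M)$ is the disjoint union of the sets $Q^*(M(-E))$ over all effective divisors $E$ on $C\setminus\Sigma$. Let $(\mu_b)_{b\geq0}$ be the convolution inverse of the constant function $1$ on the varieties $\Sym^b(C\setminus\Sigma)$. Since addition of divisors is a finite map, all values of $\mu_b$ are $O(\LL^0)$. We get
\[
[Q^*(L_\alpha)]=\sum_{b\geq0}\ \int_{E\in\Sym^b(C\setminus\Sigma)}\mu_b(E)\,[Q(L_\alpha(-E))].
\]

In the term indexed by $b$ we have $q=i-2b$. We use the formula from (a) in every term, and we estimate the error for the terms which belong to case (b). Such a term is zero unless $b\leq(i+\lambda)/2$, so its dimension is at most $(i+\lambda)/2+\lambda+A\leq i-\lambda+A$. The expression which replaces it has dimension at most $i-b+A$. This is also at most $i-\lambda+A$, because $b\geq(i-\lambda)/2-A$ in case (b). Therefore
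\[
[Q^*(L_\alpha)]=\LL^i\big(\xi+O(\LL^{A-\lambda})\big),\qquad
\xi:=u\,\LL^{2-2g-2\ell}\sum_{b\geq0}\LL^{-2b}\int\mu_b.
\]
The element $\xi\in\Mhat_F$ depends only on $C$ and $\Sigma$. Dividing by the scalars and integrating over $\phi$ gives
\[
h(L,y)=\frac{\xi}{\LL-1}\,\LL^{-w}\sum_{j\leq\lambda}[S_j]+O(\LL^{A-\lambda}).
\]
The main term is the same for $(L',y')$, so we are done.
\end{proof}

\subsection{Existence of the limit}

\begin{proposition}\label{prop:limit}
There is an element $\theta_G\in\Mhat_k$ and a constant $\varepsilon>0$ such that, for all $\Sigma$, all $d\in\Z^\Delta$, all $L\in\Pic^d$, and all $y\in Y_\Sigma$,
\[
h(L,y)=\frac{\theta_G}{[Y_\Sigma]}+O(\LL^{A-\varepsilon\min d}).
\]
\end{proposition}

\begin{proof}
For $\lambda\geq1$, let $d^\lambda$ be $3\lambda$ times the sum of the positive coroots. Then $\langle\alpha,d^\lambda\rangle=6\lambda$ for all $\alpha\in\Delta$. Let $y_0$ be the constant map to the base point of $Y$, and set $h_\lambda:=h\big((\calO(d^\lambda_\alpha c))_\alpha,y_0\big)$. We claim that
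\begin{equation}\label{eq:cauchy}
h(L,y)=h_\lambda+O(\LL^{A-\lambda})\qquad\text{whenever }d_\alpha\geq d^\lambda_\alpha\text{ for all }\alpha.
\end{equation}
We prove this by applying Lemma \ref{lem:rank one} repeatedly. The number of applications does not affect the error term.

Suppose first that $d\neq d^\lambda$. Since the symmetrized Cartan matrix is positive definite, there is some $\alpha$ with $d_\alpha>d_\alpha^\lambda$ and $\langle\alpha,d-d^\lambda\rangle\geq1$. Then $\langle\alpha,d-\alpha^\vee\rangle\geq6\lambda-1\geq5\lambda$, so we may replace $L_\alpha$ by $L_\alpha(-c)$. After finitely many such steps we have $d=d^\lambda$.

In degree $d^\lambda$, the lemma applies to every simple root. So we may replace each $L_\alpha$ in turn by $\calO(d_\alpha^\lambda c)$. It remains to change $y$. On each connected component of $\Sigma$, the map $y$ factors through a Weyl translate of the big cell. The groups $P_{\{\alpha\}}(\Sigma)$ generate a subgroup which contains representatives of the Weyl group and all root subgroups. Hence $y=p_1\cdots p_sy_0$ with $p_\nu\in P_{\{\alpha_\nu\}}(\Sigma)$. The points $p_1\cdots p_{\nu-1}y_0$ and $p_1\cdots p_\nu y_0$ have the same image in $G/P_{\{\alpha_\nu\}}$, so we may replace $y$ by $y_0$. This proves \eqref{eq:cauchy}.

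It follows that $h_\lambda$ converges to some $h_\Sigma\in\Mhat_F$, with $h_\lambda=h_\Sigma+O(\LL^{A-\lambda})$. Taking the largest $\lambda$ allowed in \eqref{eq:cauchy} gives $h(L,y)=h_\Sigma+O(\LL^{A-\varepsilon\min d})$, where $\varepsilon$ depends only on $G$. If no $\lambda$ is allowed, then $\min d$ is bounded above, and the same estimate follows from \eqref{eq:apriori}.

Integrating over $y$ gives
\begin{equation}\label{eq:theta}
[\Hom(C,Y;L)]\,\LL^{-2|d|}\approx[Y_\Sigma]\,h_\Sigma.
\end{equation}
The left side does not involve $\Sigma$. So $\theta_G:=[Y_\Sigma]h_\Sigma$ is independent of $\Sigma$, and taking $\Sigma=\{c\}$ shows that it comes from $\Mhat_k$.
\end{proof}

\subsection{Twisted flag bundles}

Let $H$ be a linear algebraic group which acts on $Y$, and suppose that the $\calL_\alpha$ are $H$-linearized. A \emph{twist} $\eta$ consists of elements $\eta_x\in H(K_x)$ for $x$ in a nonempty finite set $\Sigma_0$ of closed points of $C_F$.

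For $f:C\to Y$, let $L_\alpha^\eta(f)$ be the line bundle obtained from $f^*\calL_\alpha$ by using the lattice $(\eta_xf)^*\calL_\alpha$ at each $x\in\Sigma_0$. In the same way, let $\deg^\eta(f)$ be the degree of the modified pullback of the anticanonical bundle. In other words, we regard $f$ as a section of the flag bundle with transition functions $\eta_x$. Set
\[
h^\eta(L):=\int_{\{f\,:\,L^\eta(f)\cong L\}}\LL^{-\deg^\eta(f)}.
\]
We call a set of twists \emph{bounded} if the degree of $\Sigma_0$ is bounded, and the matrices $\eta_x^{\pm1}$ have poles of bounded order in a fixed faithful representation.

\begin{proposition}\label{prop:twist}
We have $h^\eta(L)\approx\theta_G$, uniformly for $\eta$ in any bounded set of twists.
\end{proposition}

\begin{proof}
Write $L^\eta_\alpha(f)=f^*\calL_\alpha\otimes\calO(E_\alpha)$, where $E_\alpha$ is supported on $\Sigma_0$, and write $\deg^\eta(f)=\deg f^*T_Y+j$. Since $\calL_\alpha$ is globally generated, the germ of $f$ at $x$ gives a primitive vector in $H^0(\calL_\alpha)^\vee\otimes R_x$. The coefficient of $x$ in $E_\alpha$ is determined by the valuation of the image of this vector under $\eta_x$. The same applies to the anticanonical bundle. Therefore $E=(E_\alpha)$ and $j$ are bounded, and they depend only on $y=f|_\Sigma$, where $\Sigma$ is the $l$-th infinitesimal neighbourhood of $\Sigma_0$ for some bounded $l$. By Proposition \ref{prop:limit},
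\[
h^\eta(L)=\int_{y\in Y_\Sigma}h\big(L(-E(y)),y\big)\,\LL^{-j(y)}\approx\frac{\theta_G}{[Y_\Sigma]}\int_{y\in Y_\Sigma}\LL^{-j(y)}.
\]

It remains to show that the last integral is $[Y_\Sigma]$. Since $F$ is perfect, $\prod_{x\in\Sigma_0}R_x\cong F_1[[t]]$ for an \'etale $F$-algebra $F_1$. Let $Y_1$ be the Weil restriction of $Y_{F_1}$ to $F$, so that $Y_\Sigma=J_lY_1$. Then $\eta$ is an automorphism of $(Y_1)_K$, and $j$ is the order of its Jacobian. Since $Y_1$ is proper, $\eta$ permutes the arcs of $Y_1$. We apply Lemma \ref{lem:change} to each level set of $j$ and add the results, which gives the claim.
\end{proof}

\subsection{The value of the limit}

\begin{proposition}\label{prop:value}
We have $\theta_G=\LL^{(1-g)n}\beta^{\#\Delta}\omega(Y)$. In particular, $\theta_G$ is a unit.
\end{proposition}

\begin{proof}
We regard $Y$ as a solvable compactification of $U:=U_B$, with boundary $D$. Let $C^\circ:=C\setminus\{c\}$, and let $t$ be the local parameter at $c$. Since $h^1(C,\calO)=g$, there is a $g$-dimensional subspace $W\subseteq K_c$, defined over $k$, such that
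\[
K_c=tR_c\oplus W\oplus\calO(C^\circ).
\]
Order the root subgroups $u_1,\ldots,u_n:\G_a\to U$ by height, and set
\[
\Omega:=\{u_1(w_1)\cdots u_n(w_n):w_\nu\in W\}\cong\mathbb A^{gn}.
\]
Let $U_1$ be the kernel of $U(R_c)\to U$, and let $\Gamma:=U(\calO(C^\circ))$. Then multiplication
\begin{equation}\label{eq:factor}
U_1\times\Omega\times\Gamma\longrightarrow U(K_c)
\end{equation}
is a bijection. Indeed, the ordering gives a central series with quotients $\G_a$, and the claim follows by induction along this series from the decomposition of $K_c$.

Consider the pairs $(\eta,f)$ with $\eta\in\Omega$ and $f\in U(F(C))$. To such a pair we attach the principal parts of $f$ on $C^\circ$, and the principal part of $\eta f$ at $c$. We regard $\eta$ as a twist at $c$. The equations of the $D_\alpha$ are $U$-invariant. So if these principal parts lie in $\calZ(L)$ with $L\in\Pic^d$, then $L^\eta(f)\cong L$ and $\deg^\eta(f)=2|d|$.

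Fix a geometric point $z\in\calZ(L)$, and let $z_c\subseteq U(K_c)$ be its coset at $c$. By Lemma \ref{lem:ML}, the elements $f$ with the correct principal parts on $C^\circ$ form a single coset $\Gamma f_0$. By \eqref{eq:factor}, the map $(\eta,f)\mapsto U_1\eta f$ is a bijection from the pairs above $z$ to $U_1\backslash z_c$. This map involves no choices and only jets of bounded order, and its target is a $U$-torsor. Hence every fibre has class $\LL^n$, and
\begin{equation}\label{eq:average}
\LL^n\,[\calZ(L)]\,\LL^{-2|d|}=\int_{\eta\in\Omega}h^\eta(L)-\epsilon(L),
\end{equation}
where $\epsilon(L)$ is the contribution of the morphisms $f$ with image in $D$.

We claim that $\epsilon(L)\to0$ as $\min d\to\infty$. The line bundles $f^*\calL_\alpha$ of such a morphism differ from the $L_\alpha$ by bounded multiples of $c$, and the weight $\LL^{-\deg^\eta(f)}$ is $\LL^{-2|d|}$ up to a bounded power of $\LL$. For any $l$, the $l$-jet of $f$ at $c$ lies in $J_lD$. By Proposition \ref{prop:contact}, this subset of $J_lY$ has codimension at least $(l+1)/\mu$. Now apply Proposition \ref{prop:limit} with $\Sigma=(l+1)c$, together with \ref{K2}. For each $l$, we get $\epsilon(L)=O(\LL^{A'-l/\mu})$ once $\min d$ is large enough, where $A'$ is independent of $l$. This proves the claim.

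We let $\min d\to\infty$ in \eqref{eq:average}, with $L_\alpha=\calO(d_\alpha c)$. The set of twists $\Omega$ is bounded, so Theorem \ref{thm:principal parts} and Proposition \ref{prop:twist} give $\LL^n\beta^{\#\Delta}\omega(Y)=\LL^{gn}\theta_G$.
\end{proof}

\subsection{The proof}

\begin{proof}[Proof of Theorem \ref{thm:flag}]
For $P=B$, the theorem follows from \eqref{eq:theta} and Proposition \ref{prop:value}. So suppose that $P=P_I$ with $I\neq\varnothing$. The fibre $P/B$ of $G/B\to G/P$ is the full flag variety of the derived group $G_I$ of a Levi subgroup, and $G_I$ is simply connected. For $\alpha\in I$, the bundles $\calL_\alpha$ restrict to the corresponding bundles on $P/B$, and these are $P$-linearized.

Fix $e\in\N^\calC$ and $L\in\Pic^e(F)$. For $d'\in\N^I$, set $L':=(\calO(d'_\alpha c))_{\alpha\in I}$, and consider the projection
\[
\Hom(C,G/B;(L,L'))\longrightarrow\Hom(C,G/P;L).
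\]
The $P$-torsor $G\to G/P$ is trivial over each Weyl translate of the big cell. Given $\phi$ in the target, we choose one such translate which meets its image, and we use other translates at the finitely many remaining points of $C$. The transition functions define a twist $\eta(\phi)$ for the action of $P$ on $P/B$; if there are no remaining points, we take the identity at $c$. These twists form a bounded set, because $e$ is fixed.

The lifts of $\phi$ to $G/B$ are the morphisms $f:C\to P/B$ with $L^{\eta(\phi)}(f)\cong L'$. The anticanonical degree of such a lift is $\kappa\cdot e+\deg^{\eta(\phi)}(f)$. By Proposition \ref{prop:twist} for $G_I$, we get
\[
\lim_{\min d'\to\infty}[\Hom(C,G/B;(L,L'))]\,\LL^{-2|e|-2|d'|}=[\Hom(C,G/P;L)]\,\LL^{-\kappa\cdot e}\,\theta_{G_I}.
\]
By \eqref{eq:theta}, the left side is $\theta_G+O(\LL^{A-\varepsilon\min e})$, with constants independent of $e$, $F$, and $L$. Since $\theta_{G_I}$ is a unit, it follows that
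\[
[\Hom(C,G/P;L)]\,\LL^{-\kappa\cdot e}\approx\theta_G/\theta_{G_I}.
\]
Finally, $[G/B]=[G/P][P/B]$, so $\omega(G/B)=\omega(G/P)\,\omega(P/B)$ by \ref{E4}. Proposition \ref{prop:value} now shows that $\theta_G/\theta_{G_I}$ is the required constant.
\end{proof}

\appendix
\section{Arcs with high contact along a divisor}

In this appendix we record an elementary estimate on contact loci. The proof does not use resolution of singularities, so it is valid in every characteristic.

\begin{proposition}\label{prop:contact}
Let $D$ be a reduced divisor on a smooth $k$-variety $X$ of dimension $n$, and let $\mu$ be an upper bound for its multiplicities. For $j\geq1$, the cylinder of arcs with $\ord D\geq j$ has codimension at least $j/\mu$. For $j\geq2$, it has codimension at least $2$.
\end{proposition}

\begin{proof}
Since $k$ is perfect, we may assume that it is algebraically closed. For the second claim, the $1$-jet of such an arc is a tangent vector to $D$. The tangent vectors at smooth points of $D$ form a set of dimension $2(n-1)$. Those at singular points form a set of dimension at most $(n-2)+n$. Both sets have codimension at least $2$ in $J_1X$.

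For the first claim, fix $x\in D$. By Weierstrass preparation, there are formal coordinates $x_1,\ldots,x_n$ at $x$ in which $D$ is defined by a monic polynomial in $x_n$ of degree at most $\mu$. Fix the series $x_1(t),\ldots,x_{n-1}(t)$, and factor this polynomial over an algebraic closure of $K$. If its value has order at least $j$, then $x_n(t)$ agrees with one of its roots to order at least $j/\mu$. This leaves finitely many possibilities for the coefficients of $t,\ldots,t^{\lceil j/\mu\rceil-1}$ in $x_n(t)$. So the arcs in question have codimension at least $\lceil j/\mu\rceil-1$ among the arcs centred at $x$. The condition $x\in D$ adds $1$ to the codimension.
\end{proof}

\end{document}
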